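\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools,mathrsfs}
\usepackage{microtype,enumitem}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
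\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bC}{\overline{\mathcal C}}
\newcommand{\bH}{\overline{\mathcal H}}
\newcommand{\sD}{\mathsf D}
\newcommand{\sF}{\mathsf F}
\newcommand{\sH}{\mathsf H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sU}{\mathsf U}
\newcommand{\sW}{\mathsf W}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title[S-Duality for Koszul-Perverse Sheaves]
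{S-Duality for Koszul-Perverse Sheaves\\ on the Space of Triples of $GL_n$\\ with Adjoint Matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the S-duality conjecture of Cautis and Williams for $GL_n$.
The Koszul-perverse heart attached to the adjoint representation has a
monoidal autoequivalence that exchanges Wilson and 't~Hooft lines and
takes the simple object with charges $(\lambda,\mu)$ to the simple object
with charges $(-\mu,\lambda)$. The equivalence extends to all equivariant
coherent complexes on the derived space of triples. This proves, for
$GL_n$, the classical local form of geometric Langlands duality conjectured
by Bezrukavnikov, Finkelberg, and Mirkovi\'c. We obtain the equivalence
from Arinkin's autoduality of compactified Jacobians, by showing that the
heart can be recovered from its action on Higgs bundles with a pole of
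large order.
\end{abstract}

\maketitle

\section{Introduction}

For an integer $n\geq2$, let $G=GL_n$ act by conjugation on
$\g=\mathfrak{gl}_n$. This pair belongs to the quiver with one vertex and
one loop, and its gauge theory is four-dimensional $\cN=4$ Yang--Mills
theory. Put $O=\C[[t]]$, let $\cR$ be the derived space of triples of
$(G,\g)$ \cite{BFN18,CW26}, and set
\[
 \cH_n=\Coh^{G_O\rtimes\TT}(\cR),\qquad
 \TT=\C^\times_{\mathrm{rot}}\times\C^\times_{\mathrm{sc}},
\]
where the two factors of $\TT$ rotate the loop and scale $\g$.
The Grothendieck ring of $\cH_n$ is the quantized $K$-theoretic Coulomb
branch of the pair, a form of the spherical double affine Hecke algebra.

The Koszul-perverse heart $\cC_n\subset\cH_n$ of Cautis and Williams is a
rigid monoidal abelian category of finite length. Up to grading shifts, its
simple objects $\cP_{\lambda,\mu}$ are indexed by
$(\Z^n\times\Z^n)/S_n$. The two halves of the label have very different
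origins: $\lambda$ selects an orbit in the affine Grassmannian, and $\mu$
selects a vector bundle on it. With $\omega_k=(1^k,0^{n-k})$, the basic
examples are
\[
 \sW=\cP_{0,\omega_1},\qquad \sH=\cP_{\omega_1,0}.
\]
The Wilson line $\sW$ is the standard representation placed on the unit
orbit. The 't~Hooft line $\sH$ is the structure sheaf of the classical locus
of $\cR$ over the orbit $\mathbb P^{n-1}$.

Bezrukavnikov, Finkelberg, and Mirkovi\'c conjectured that the convolution
categories $\Coh^{G_O}(\cR)$ of Langlands dual groups are monoidally
equivalent \cite[Sec.~7.9]{BFM05}. Cautis and Williams conjectured a
monoidal equivalence of the hearts that exchanges the two halves of the
label \cite[Conj.~1.6]{CW26}. We prove both conjectures for the self-dual
group $GL_n$.

\begin{theoremA}
For every $n\geq2$ there is a $\C$-linear monoidal autoequivalence $\sS$ of
$\cH_n$, commuting with the grading shifts, such that:
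\begin{enumerate}[label=\textup{(\roman*)}]
\item $\sS$ is t-exact, and so restricts to a monoidal autoequivalence of
$\cC_n$;
\item $\sS(\sH)\cong\sW$, $\sS(\sW)\cong\sH^\vee$, and for all $\lambda,\mu$
there is an isomorphism up to grading shifts
\[
 \sS(\cP_{\lambda,\mu})\cong\cP_{-\mu,\lambda};
\]
\item $\sS$ induces a monoidal autoequivalence of the ungraded category
$\Coh^{G_O}(\cR)$.
\end{enumerate}
Moreover, the action of every element of $SL_2(\Z)$ on the labels is
realized by a t-exact monoidal autoequivalence of $\cH_n$.
See Theorems~\ref{thm:S} and~\ref{thm:labels}.
\end{theoremA}

In particular, the structure constants of the canonical basis of this
Coulomb branch, and all extension groups between simple objects, are
$SL_2(\Z)$-invariant up to normalizing shifts.

The proof rests on three structural results. The unipotent part of the
centre of the loop group splits off from $\cH_n$ as a tensor factor. Let
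$\bC_n$ be the heart of the other factor (Section~\ref{sec:centre}); it has
the same simple objects as $\cC_n$. A \emph{word} is a finite direct sum of
grading shifts of convolution products of $\sW$, $\sH$, and their duals.

\begin{theoremB}
For every $n\geq2$ the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The realization functor $D^b(\cC_n)\to\cH_n$ is an equivalence.
\item Every object of $\bC_n$ is a subquotient of a word.
\item Given $M,N\in\bC_n$ and $\ell\gg0$, the morphisms $M\to N$ are
exactly the morphisms between their Hecke kernels on an explicit open
stack of $\cO(\ell)$-valued Higgs bundles on $\mathbb P^1$ with integral
spectral curves, in any fixed degree and central weight.
\end{enumerate}
See Proposition~\ref{prop:Db} and Theorems~\ref{thm:subquotient}
and~\ref{thm:ff}.
\end{theoremB}

\subsection{Outline of the proof}

The category $\bC_n$ acts on sheaves on a moduli stack of Higgs bundles by
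Hecke modifications at a point. Where the spectral curves are integral,
this stack carries Arinkin's Fourier--Mukai transform \cite{Ari13}, which
exchanges the actions of $\sW$ and $\sH$. We show that conjugation by the
transform preserves the image of the whole heart.

Section~\ref{sec:generation} is local. Resolutions on convolution varieties
and Quot schemes give parts (i) and (ii) of Theorem~B. We also show that
each object of $\bC_n$ can be built from words using extensions, direct
summands, and the shift $[1]$, without using $[-1]$.

Section~\ref{sec:global} proves part (iii). The difference between local
and global morphisms is governed by automorphisms of Higgs bundles away
from the point of modification. Their contribution vanishes in the
relevant degrees because $\fsl_n$ has no invariant vectors. The Higgs
bundles that must be removed to apply Arinkin's theorem form a set whose
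codimension tends to infinity with $\ell$.

Section~\ref{sec:transport} passes to an ultraproduct over $\ell$ and
transports objects through the Fourier--Mukai transform. This gives one
equivalence for each degree and central weight. Wilson and Hecke operators
at a second point identify these equivalences with one another, which
yields the monoidal structure. Section~\ref{sec:S} restores the centre and
determines the labels by a convexity argument.

\subsection{Related work}

For quivers without loops, the Coulomb branch has the cluster structure of
Schrader and Shapiro \cite{SS19}. Liu \cite{Liu26} realizes its mutations
in the Koszul-perverse heart for a family of star-shaped quivers. That
work, our starting point, uses one monoidal symmetry of the heart, the
determinant twist \cite[Sec.~7.1]{Liu26}. For adjoint matter the twist
realizes the unipotent generator of $SL_2(\Z)$, and Theorem~A supplies the
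other generator. For quivers of finite type, Cautis and Vasserot
\cite{CV26} relate the heart to quiver Hecke algebras.

The closest earlier result is due to Liang \cite{Lia26}, who proves in
type~$A$ the coherent Satake equivalence proposed in
\cite[Conj.~1.7]{CW26}. It concerns the semisimple subcategory formed by the
objects $\cP_{\lambda,0}$; see also Fedorov \cite{Fed21}. Theorem~A treats
all charges and all extensions. The corresponding symmetry of the algebra
is Cherednik's Fourier transform \cite{Che05}, and the physical prediction
is discussed by Kapustin and Saulina \cite{KS09}. For the elliptic Hall
algebra, which is the limit $n\to\infty$, see the canonical basis of
Schiffmann \cite{Sch12} and the category studied by Bezrukavnikov, Losev,
and Ma \cite{BLM26}.

The exchange of Wilson and Hecke operators on Hitchin systems was
formulated by Donagi and Pantev \cite{DP12}. Toda \cite{Tod26} proves it for
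Arinkin's transform over reduced spectral curves, for Higgs fields with
values in the canonical bundle. We need an equivariant version with a
different twist and include a proof (Proposition~\ref{prop:WH}), which
adapts arguments of Arinkin and of Maulik, Shen, and Yin \cite{MSY23}.
The invariant theory in the proof of Theorem~\ref{thm:ff} is an elementary
degree-zero case of Teleman's Borel--Weil--Bott theory \cite{Tel98}.
Theorem~B(i) is an analogue of Achar's theorem for the nilpotent cone
\cite{Ach12}.

\subsection{Conventions}

We work over $\C$ and put $K=\C((t))$. Fiber products, pullbacks, and
pushforwards are derived unless applied to cohomology sheaves. Sheaves and
morphisms are $\TT$-equivariant. Linear functions on $\g$ have scaling
degree one, and $\cO\langle-1\rangle$ is generated in scaling degree one.
The \emph{total degree} is the sum of the cohomological and scaling
degrees. A \emph{grading shift} is a composite of twists by rotation
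characters and powers of the Koszul shift $[1]\langle-1\rangle$.
Let $\cV\subset D^b(\Rep\TT)$ consist of the objects of total degree zero,
so that $D^b(\cV)=D^b(\Rep\TT)$. We drop the subscript $n$.

\section{Preliminaries}

\subsection{The convolution category and its heart}

Put $\cY=\g_O/G_O$ and $\cX=\cY\times_{\g_K/G_K}\cY=\cR/G_O$, with
projections $p_1,p_2$ and unit $e\colon\cY\to\cX$. A point of $\cX$ consists
of two lattices $L,L'$ and an endomorphism $\phi$ preserving both.
The tangent space to the affine Grassmannian $\Gr$ at $L'$ is
$\Hom_O(L',K^n/L')$, and $\cR\subset\Gr\times\g_O$ is the derived zero locus
of the infinitesimal action.

For $F\in\cH=\Coh(\cX)$, push $F$ forward to $\Gr\times\g_O$ and restrict it
to $\phi=0$. The result is a coherent complex
$\sigma^*F=\bigoplus_s(\sigma^*F)_s$ on $\Gr$, graded by scaling degree.
For dominant $\lambda$, let $\Gr_\lambda$ be the orbit of $t^\lambda O^n$.
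We normalize the perverse coherent t-structure so that vector bundles on
$\Gr_\lambda$ lie in degree
\[
 \kappa(\lambda)=\sum_i(i-1)\lambda_i
 =\tfrac12\Bigl((n-1)\sum_i\lambda_i-\dim\Gr_\lambda\Bigr).
\]
This differs from the convention of \cite{CW26} by a monoidal regrading
\cite[Sec.~2.1]{Liu26}.

\begin{theorem}[Cautis--Williams, {\cite[Thms.~4.1, 5.1, 6.1]{CW26}}]
\label{thm:CW}
The category $\cH$ has a bounded t-structure in which $F\in\cH^{\leq0}$,
respectively $F\in\cH^{\geq0}$, if and only if every $(\sigma^*F)_s[-s]$ lies
in nonpositive, respectively nonnegative, perverse degrees. Its heart $\cC$
has finite length, is closed under convolution, and is rigid. The two duals
are obtained by interchanging $L$ and $L'$ and applying Grothendieck duality
relative to $p_1$ or $p_2$.

Let $\cE_\mu$ be the irreducible equivariant bundle on $\Gr_\lambda$ with
extreme weight $\mu$. There is a unique simple object $\cP_{\lambda,\mu}$
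supported over $\overline{\Gr}_\lambda$ which over $\Gr_\lambda$ is the
pullback of $\cE_\mu\langle-\kappa(\lambda)\rangle$ to the classical locus
of $\cR$. Every simple object is a grading shift of one of these.
\end{theorem}

We write $\pH^i$ for cohomology in this t-structure. Morphism spaces in
$\cC$ are finite-dimensional \cite[Sec.~2.5]{Liu26}. An object $M$ has
\emph{degree} $|M|=(a,b)\in\Z^2$ if it lies over the component where $L'$
has index $a$ in $L$ and the scalars of $G$ act on it with weight $b$.
Every object is a direct sum of homogeneous ones, and convolution adds
degrees.

The functor $e_*$ is t-exact for the analogous t-structure on $\Coh(\cY)$.
The heart of the latter consists of the bounded linear complexes
\[
 \cdots\to V_1\otimes\cO\langle-1\rangle\to V_0\otimes\cO
 \to V_{-1}\otimes\cO\langle1\rangle\to\cdots,
\]
where the $V_s$ are finite-dimensional representations of
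$G_O\rtimes\C^\times_{\mathrm{rot}}$. We call these objects, and their images
under $e_*$, \emph{Wilson lines}. By Koszul duality between symmetric and
exterior algebras \cite{BGS96}, applied equivariantly at each jet level,
$\Coh(\cY)$ is the bounded derived category of this heart.

\subsection{Charts}

\begin{definition}
A \emph{chart} consists of a projective scheme $Y$ on which
$G_O\rtimes\C^\times_{\mathrm{rot}}$ acts through a finite jet level, an ample
equivariant line bundle $\cL$, an equivariant map $\pi\colon Y\to\Gr$, an
equivariant vector bundle $\cT$, and a factorization
$\g_O\otimes\cO_Y\to\cT\to\pi^*T\Gr$ of the infinitesimal action.
Let $\cX_Y\subset(Y\times\g_O)/G_O$ be the derived zero locus of the resulting
section of $\cT\langle1\rangle$. It has proper maps $\pi\colon\cX_Y\to\cX$ and
$q=p_1\pi\colon\cX_Y\to\cY$.
\end{definition}

For $F\in\Coh(\cX_Y)$, the restriction $\sigma^*F$ to $\phi=0$ is a coherent
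module over $\bigoplus_s\Lambda^s\cT^*[s]\langle-s\rangle$, and $\sigma^*$
commutes with $\pi_*$ and $q_*$. A chart is a \emph{stage} if $Y$ is a closed
subscheme of $\Gr$ and $\cT$ is a subbundle of $T\Gr|_Y$. The category $\cH$
is the colimit of the categories $\Coh(\cX_Y)$ over all stages. We use three
families of \emph{standard charts}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $\mathbf k=(k_1,\ldots,k_m)$, the convolution variety
$Y_{\mathbf k}$ parametrizes chains $L=L_0\supset\cdots\supset L_m=L'$ with
$tL_{j-1}\subset L_j$ and $\dim L_{j-1}/L_j=k_j$. We take
$\cT=TY_{\mathbf k}$, and $\cL$ is a product of powers of the bundles
$\det(L_{j-1}/L_j)$. The map $\pi$ is a semismall resolution of
$\overline{\Gr}_\lambda$, where $\lambda=\sum_j\omega_{k_j}$. Put
$\kappa_Y=\kappa(\lambda)$.
\item The smooth variety $Q_a$ of submodules of colength $a$ in $\C[t]^n$ is
flat over $\mathbb A^a/S_a$. For a finite rotation-stable subscheme $D$ of the
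base, let $Q_{a,D}$ be its preimage, with $\cT$ the restriction of $TQ_a$.
\item The variety $\widetilde Q_a$ of chains of $a$ submodules, each of
colength one in the preceding one, is smooth over $\mathbb A^a$. Define
$\widetilde Q_{a,D}$ in the same way for $D\subset\mathbb A^a$.
\end{enumerate}
In cases (b) and (c), put $\kappa_Y=0$. For an equivariant perfect complex
$\cE$ on a standard chart, set
\[
 \sD_Y(\cE)=\pi_*(\cE|_{\cX_Y})\langle-\kappa_Y\rangle.
\]

\begin{lemma}
\label{lem:perverse}
If $Y$ is a standard chart and $\cE$ is a vector bundle, then
$\sD_Y(\cE)\in\cC$. If $F\in\Coh(\cX_Y)$ and the cohomology of $\sigma^*F$ lies
in total degrees at most $m+\kappa_Y$, then $\pi_*F\in\cH^{\leq m}$.
\end{lemma}

\begin{proof}
In each case $Y$ is Cohen--Macaulay and $\pi$ is semismall onto a Schubert
variety. The bound on fiber dimensions puts $\pi_*\mathcal F[-\kappa_Y]$ in
nonpositive perverse degrees for every equivariant coherent sheaf
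$\mathcal F$. By Grothendieck duality it is perverse when $\mathcal F$ is a
vector bundle. Apply these facts to the cohomology sheaves of $\sigma^*F$
and to the bundles $\cE\otimes\Lambda^s\cT^*$.
\end{proof}

The stack $\cX_{Y_{\mathbf k}}$ is the derived moduli stack of chains preserved
by $\phi$. Concatenation of chains and base change therefore give
\begin{equation}
\label{eq:product}
 \sD_Y(\cE)*\sD_{Y'}(\cE')\cong
 \sD_{Y\widetilde\times Y'}(\cE\,\widetilde\boxtimes\,\cE')
\end{equation}
for convolution varieties, and likewise for the charts (c). For a Wilson
line $V$ we have $V*\pi_*F\cong\pi_*(q^*V\otimes F)$.

The object $\sU=\sD_{Y_{(n)}}(\cO)$ is invertible, and convolution with it
replaces $L'$ by $tL'$. The translates of the charts (b) by negative powers
of $t$ are cofinal among stages, because the bundles
$\Hom(L',t^{-k}L/L')$ exhaust $T\Gr$. Hence
\begin{equation}
\label{eq:cofinal}
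 \text{for every $F\in\cH$, some $\sU^{*k}*F$ is pushed forward from a chart
 $Q_{a,D}$.}
\end{equation}
Finally, if $Y$ is smooth and $\cT=TY$, adjunction gives
\begin{equation}
\label{eq:omega}
 \omega_{\cX_Y/\cY}\cong\omega_Y\otimes\det(TY\langle1\rangle)
 \cong\cO\langle\dim Y\rangle.
\end{equation}
Thus both duals of $\sH=\sD_{Y_{(1)}}(\cO)$ are isomorphic to
$\sH^\vee=\sH^t\langle n-1\rangle$, where $(\ )^t$ interchanges $L$ and $L'$.

\subsection{Splitting off the centre}
\label{sec:centre}

As a group ind-scheme, $K^\times=t^\Z\times\mathbb G_m\times Z_+\times Z_-$,
where $Z_+=1+tO$ and $Z_-$ consists of the polynomials in $t^{-1}$ with
constant term $1$ and other coefficients nilpotent. The groups $Z_\pm$ have
unique $n$th roots. Consequently
\[
 G_K=\overline G_K\times Z_+\times Z_-,\qquad
 G_O=\overline G_O\times Z_+,\qquad \g=\fsl_n\oplus\C,
\]
where a bar means that the determinant lies in $t^\Z\times\mathbb G_m$.
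This decomposes the groupoid $\cX$ as a product $\overline\cX\times\cX^Z$.
Let $\bH$ and $\cH^Z$ be the two convolution categories. We define
$\overline\cY$, $\overline\Gr$, the t-structure, the heart $\bC$, Wilson lines,
stages, and the charts (a) for $\bH$ as above.

The reduced Grassmannian of the central factor is a point. The functor
$R\Gamma\circ\sigma^*\colon\cH^Z\to D^b(\cV)$ is monoidal, because it is the
convolution action on the fiber product of $O/Z_+$ and
$t^{-1}\C[t^{-1}]/Z_-$ over $K/(Z_+\times Z_-)$, which is a point. Applying it
in the second variable gives t-exact monoidal functors
\[
 \iota=(-)\boxtimes\mathbf1\colon\bH\to\cH,\qquad
 r\colon\cH\to\bH,\qquad r\iota\cong\id.
\]
They preserve supports and Wilson lines, and they identify the simple
objects on the two sides. In particular $\bC$ is rigid. The external product
is fully faithful by the K\"unneth formula, and its image contains all simple
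objects. It therefore gives a monoidal equivalence
\begin{equation}
\label{eq:kunneth}
 \bH\otimes_{D^b(\cV)}\cH^Z\xrightarrow{\ \sim\ }\cH.
\end{equation}

\section{Generation by Wilson and 't Hooft lines}
\label{sec:generation}

\subsection{Resolutions on a chart}

\begin{lemma}
\label{lem:resolution}
Let $Y$ be a standard chart for $\cH$ or $\bH$, and let $F\in\Coh(\cX_Y)$.
There is a morphism $F_0\to\pi_*F$ such that $F_0$ lies in degrees $\geq0$, the
cone lies in degrees $\leq-1$, and
$\pH^0(F_0)\subset V*\sD_Y(\cL^{-k})$ for a Wilson line $V$ and an integer
$k$ with $\cL^k$ globally generated. In particular, $\pH^0(\pi_*F)$ is a
subquotient of $V*\sD_Y(\cL^{-k})$.
\end{lemma}

\begin{proof}
Write $F\leq m$ if the cohomology of $\sigma^*F$ lies in total degrees at most
$m+\kappa_Y$. This holds for some $m\geq0$. Choose $k$ so large that $\cL^k$
and the cohomology sheaves of $\sigma^*F\otimes\cL^k$ are globally generated
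and have no higher cohomology. Then
$B=q_*(F\otimes\cL^k)\langle\kappa_Y\rangle$ lies in $\Coh(\cY)^{\leq m}$.
Since $\Coh(\cY)$ is the derived category of its heart, there are a Wilson
line $V$ and a map $V[-m]\to B$ that is surjective on $\pH^m$. The adjoint
map
\[
 q^*V\otimes\cL^{-k}\langle-\kappa_Y\rangle[-m]\longrightarrow F
\]
becomes surjective on cohomology in the top total degree after applying
$\sigma^*$. Its cone $F'$ thus satisfies $F'\leq m-1$.

Repeat this until the cone $F''$ satisfies $F''\leq-1$, and let $F_0$ be the
fiber of $\pi_*F\to\pi_*F''$. By Lemma~\ref{lem:perverse}, $\pi_*F''$ lies in
degrees $\leq-1$. By the octahedral axiom, $F_0$ has a filtration with
successive cones $P_m[-m],\ldots,P_1[-1],P_0$, where each $P_j$ is an object
of the heart of the form $V*\sD_Y(\cL^{-k})$. Hence $F_0$ lies in degrees
$\geq0$ and $\pH^0(F_0)\subset P_0$.
\end{proof}

\begin{proposition}
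\label{prop:Db}
The realization functors $D^b(\cC)\to\cH$ and $D^b(\bC)\to\bH$ are monoidal
$D^b(\cV)$-linear equivalences.
\end{proposition}

\begin{proof}
Let $F\in\cH^{\leq0}$. By \eqref{eq:cofinal} and Lemma~\ref{lem:resolution},
there is a map $F_0\to F$ with $F_0\in\cH^{\geq0}$ and cone in $\cH^{\leq-1}$.
Then $F_0\in\cC$, and $F_0\to\pH^0(F)$ is surjective. Apply this to the fiber
of a morphism $\xi\colon M\to N[i]$ with $M,N\in\cC$ and $i>0$. We obtain an
epimorphism $F_0\to M$ that kills $\xi$. This is the criterion of
\cite[Prop.~3.1.16]{BBD82} for realization to be an equivalence. Applying $r$
gives the same criterion for $\bH$. The monoidal and linear structures come
from the universal property of $D^b$ for exact functors to stable
$\infty$-categories \cite[Sec.~7.4]{BCKW19}, applied in each variable.
\end{proof}

\subsection{Simple objects}

For the rest of this section we work in $\bH$ unless stated otherwise.
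Let $\cG$ be the smallest class of objects that contains the words and is
closed under extensions, direct summands, and $[1]$. It lies in
$\bH^{\leq0}$ and is closed under convolution. Every simple Wilson line is a
summand of a word in $\sW$ and $\sW^\vee$, so $\cG$ contains all Wilson lines.

\begin{lemma}
\label{lem:summand}
For $1\leq k\leq n$, the object $\cP_{\omega_k,0}=\sD_{Y_{(k)}}(\cO)$ is a
direct summand of $\sH^{*k}$.
\end{lemma}

This is also a consequence of \cite{Lia26}; here is a direct proof.

\begin{proof}
Put $Y=Y_{(1^k)}$, $Y''=Y_{(k)}$, and $c=\binom k2$. The preimage
$Y'\subset Y$ of $Y''$ is a flag bundle over $Y''$. Both its relative
dimension and its codimension in $Y$ equal $c$. Restriction maps and the
trace maps given by \eqref{eq:omega} define morphisms in $\bH$
\[
 \cO_{\cX_{Y''}}\langle-c\rangle\to\cO_{\cX_{Y'}}\langle-c\rangle\to
 \cO_{\cX_Y}\to\cO_{\cX_{Y'}}\to\cO_{\cX_{Y''}}\langle-c\rangle.
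\]
The middle term is $\sH^{*k}$, and the composite is a scalar. We compute it
where $\phi(0)$ has distinct eigenvalues $y_i$. There the three stacks are
\'etale over $\overline\cY$, and each trace is a sum over fixed points weighted
by the ratio of the determinants of $\phi$ on the tangent spaces. The first
trace contributes $\prod_{i<j\leq k}(y_j-y_i)$ and the second contributes
$\prod_{i<j\leq k}(y_i-y_j)^{-1}$. The sum over the $k!$ fixed flags is
$\pm k!\neq0$.
\end{proof}

\begin{proposition}
\label{prop:aisle}
Every object of $\bC$ belongs to $\cG$. Every simple object is both a
quotient and a subobject of a word.
\end{proposition}

\begin{proof}
We use the following observation twice. Let $\cE$ be an equivariant coherent
sheaf on a convolution variety $Y$. Suppose it has a left resolution by
bundles $\cE_j$, all of the same jet level, with $\sD_Y(\cE_j)\in\cG$. Then
$\sD_Y(\cE)\in\cG$. Indeed, the quotient of the smooth variety $Y$ by a linear
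algebraic group has finite homological dimension, so $\cE$ is a direct summand
of a sufficiently long finite part of the resolution.

First take $Y=Y_{(k)}$. Let $\Gamma$ be the image of the stabilizer of $L'$ in
\[
 \Gamma'=GL(L/tL)\times GL(L'/tL')\times\C^\times_{\mathrm{rot}}.
\]
The irreducible representations of $\Gamma$ are those of
$GL(L/L')\times GL(L'/tL)\times\C^\times_{\mathrm{rot}}$. Each is a quotient of a
representation of $\Gamma'$, because $L/tL$ surjects onto $L/L'$ and $L'/tL'$
surjects onto $L'/tL$. In particular every character of $\Gamma$ embeds in a
representation of $\Gamma'$. By \cite[Thm.~1]{BHM63}, every representation of
$\Gamma$ then embeds in one of $\Gamma'$, and dually is a quotient of one.
An irreducible representation $V\boxtimes V'$ of $\Gamma'$ gives the object
$V*\cP_{\omega_k,0}*V'$, which lies in $\cG$ by Lemma~\ref{lem:summand}.
The observation shows that $\cP_{\omega_k,\mu}\in\cG$ for all $\mu$.

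Now let $Y$ be any convolution variety. By \eqref{eq:product},
$\sD_Y(V\otimes\cL^{-k})\in\cG$ for each representation $V$. Every equivariant
coherent sheaf $\cE$ has a left resolution by such bundles, so
$\sD_Y(\cE)\in\cG$.

We prove that $S=\cP_{\lambda,\mu}$ lies in $\cG$ by induction on
$\dim\Gr_\lambda$. Since $\sU^{\pm1}\in\cG$, we may assume $\lambda_n\geq0$
and choose a convolution variety $Y$ resolving $\overline\Gr_\lambda$.
Let $R$ be the part of scaling degree zero of the pushforward of
$\pi^!S\langle\kappa_Y\rangle$ to $Y$. It is a bounded-below equivariant
quasi-coherent complex, and
\[
 \RHom(\sD_Y(\cE),S)=\RHom(\cE,R).
\]
For vector bundles $\cE$ the left side has no negative cohomology, by
Lemma~\ref{lem:perverse}. The lowest cohomology sheaf of $R$ receives a
nonzero map from an equivariant bundle, so $R$ lies in degrees $\geq0$.
The description of $S$ in Theorem~\ref{thm:CW} embeds $\cE_\mu$ in
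$\mathscr H^0(R)|_{\Gr_\lambda}$. Extend it to an equivariant coherent subsheaf
$\cE\subset\mathscr H^0(R)$. The resulting map $\sD_Y(\cE)\to S$ is an
isomorphism over $\Gr_\lambda$. Its cone lies in $\bH^{\leq0}$ and is supported
over smaller orbits, so it belongs to $\cG$ by induction. Hence $S\in\cG$,
and $\bC\subset\cG$.

If no word had a nonzero map to $S$, then no object of $\cG$ would have one.
This is impossible since $S\in\cG$. The statement about subobjects follows by
duality.
\end{proof}

\subsection{Subquotients of words}

Let $\cC'\subset\bC$ be the class of subquotients of words. It is closed under
sums, subquotients, convolution, and duals, and it contains the simple
objects. We show that it is all of $\bC$.

\begin{lemma}
\label{lem:wilson}
Every Wilson line belongs to $\cC'$.
\end{lemma}

\begin{proof}
Fix $a\geq1$ and put $Y=Y_{(1^a)}$. Replace $\cL$ by a very ample power for
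which all $\Omega^s_Y\otimes\cL$ are globally generated and have no higher
cohomology. Then $V=q_*\cL$ is a Wilson line. Its terms are
$V_s=\Gamma(Y,\Omega^s_Y\otimes\cL)$, and its differential is contraction with
the vector field of $\phi$.

The evaluation $V*\sD_Y(\cO)\to\sD_Y(\cL)$ has an adjoint
$V\to\sD_Y(\cL)*\sD_Y(\cO)^\vee$. Let $N$ be its kernel, so that
$N*\sD_Y(\cO)\to\sD_Y(\cL)$ is zero. Applying $p_{1*}$ and composing with the
unit $\cO\to q_*\cO$ shows that $p_{1*}N\to V$ is zero. The functor $p_{1*}$ is
t-exact and conservative on objects supported over the unit orbit, so $N=0$.
Since $\sD_Y(\cL)$ and $\sD_Y(\cO)$ are products of simple objects, $V\in\cC'$.

An element of $G_O$ or $\g_O$ that preserves all lattices of colength $a$ is
scalar modulo $t^a$. Thus the kernel of $\overline G_O$ on $V_0\oplus\C^n$
lies in the $a$th congruence subgroup. Every representation of a linear
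algebraic group is a subquotient of a sum of tensor products of a faithful
representation and its dual. As $V_0\subset V$, it follows that $\cC'$ contains
every representation of jet level $a$.

The two-term complex $[V_1\to V_0]$ is a subobject of $V$. Tensor it with
$V_0^*$ and push out along $V_0\otimes V_0^*\to\C$. The result surjects onto
$[I\otimes\cO\langle-1\rangle\to\cO]$, where $I$ is the space of linear forms
in $\phi$ spanned by the matrix coefficients of the contraction. Their common
kernel consists of the $\phi$ whose vector field on $Y$ vanishes. Hence $I$
contains the dual of $\mathfrak k=\fsl_n(O/t^a)$, and
$[\mathfrak k^*\otimes\cO\langle-1\rangle\to\cO]$ belongs to $\cC'$. So does its
symmetric power of order $\dim\mathfrak k$, which is the Koszul complex
$\Lambda$ of $0\in\mathfrak k$.

Finally, a Wilson line $V'$ of jet level $a$ embeds in $V'\otimes\Lambda$.
By the projection formula this is $\sigma^*V'\otimes\Lambda$, and $\sigma^*V'$
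is a sum of grading shifts of representations of level $a$. Thus $V'\in\cC'$.
\end{proof}

\begin{lemma}
\label{lem:thick}
Every $M\in\bC$ with set-theoretic support over $\Gr_{\omega_1}$ belongs to
$\cC'$.
\end{lemma}

\begin{proof}
It suffices to find, for each simple subobject $S\subset M$, a map from $M$ to
an object of $\cC'$ that does not kill $S$. Choose a stage $(Y_0,\cT_0)$
carrying $M$. Since the orbit is closed, the cohomology of $\sigma^*M$ lies in
a single total degree. It is a graded $\Lambda^\bullet\cT_0^*$-module
$M^\sigma$, and $0\neq S^\sigma\subset M^\sigma$. By the Krull intersection
theorem there is a finite subscheme $U\subset Y_0$, supported at
$t^{\omega_1}$, such that $S^\sigma\to M^\sigma|_U$ is nonzero.

The inclusions $U\subset\overline\Gr$ and $\cT_0\subset T\overline\Gr$ define a
point of $\overline\Gr$ over the Artinian local ring
$A=\cO_U\oplus\cT_0^*|_U$. Write it as $gt^{\omega_1}$ with
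$g\in SL_n(A((t)))$. The ring $A((t))$ is local, so $g$ is a product of
elementary matrices. Each of these is conjugate to an integral matrix by some
$t^\nu$. After multiplication by a power of $t$, each $t^\nu$ is a product of
permutations of $t^{\omega_1}$. Hence some $t^kgt^{\omega_1}$ is a product of
elements of the double coset of $t^{\omega_1}$. The partial products form an
$A$-point of $Y=Y_{(1^{nk+1})}$.

Replace $M$ and $S$ by their convolutions with $\sU^{*k}$, and translate $Y_0$
and $U$ accordingly. The $A$-point consists of a lift $u\colon U\to Y$ and a
lift $\cT_0|_U\to u^*TY$ of the given tangent vectors. Choose a stage
$(Y_1,\cT_1)$ containing $(Y_0,\cT_0)$ and the image of $(Y,TY)$, and let
$f\colon\cX_Y\to\cX_{Y_1}$ be the induced map. The cohomology of $\sigma^*f^*M$
in the top total degree is
\[
 \Omega_Y^\bullet\otimes_{\Lambda^\bullet\cT_1^*}M^\sigma.
\]
This is unchanged if we replace $f^*M$ by its ordinary truncation
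$F=\tau_{\geq-m}f^*M$ with $m\gg0$, which is coherent. The two lifts map the
displayed sheaf to $M^\sigma|_U$, compatibly with restriction from $M^\sigma$.
Therefore the composite $S\to M\to\pi_*F$ is nonzero on the cohomology sheaves
of $\sigma^*$.

An object of $\bH^{\leq-1}$ has no cohomology in this total degree along the
orbit. Thus the composite does not factor through such an object, and
$S\to\pH^0(\pi_*F)$ is nonzero. The target belongs to $\cC'$ by
Lemmas~\ref{lem:resolution} and~\ref{lem:wilson}.
\end{proof}

\begin{theorem}
\label{thm:subquotient}
Every object of $\bC$ is a subquotient of a word.
\end{theorem}

\begin{proof}
Let $M\in\bC$, and work with $\iota M\in\cC$. By \eqref{eq:cofinal} and
Lemma~\ref{lem:resolution}, we may assume that $\iota M$ is a subquotient of
$V*\sD_Q(\cL^{-k})$ with $Q=Q_{a,D}$. The bundle $\cL^{-k}$ is a subbundle of
$\Gamma(Q,\cL^k)^*\otimes\cO$. Enlarging $V$, we may therefore replace
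$\sD_Q(\cL^{-k})$ by $\sD_Q(\cO)$.

Let $D'\subset\mathbb A^a$ be the preimage of $D$. The map
$p\colon\widetilde Q_a\to Q_a$ is proper, surjective, and generically finite,
so the trace splits $\Omega^s_{Q_a}\to p_*\Omega^s_{\widetilde Q_a}$. Both
varieties are flat over $\mathbb A^a/S_a$, so the splitting persists over $D$.
Hence
\[
 \sD_Q(\cO)\longrightarrow\sD_{\widetilde Q_{a,D'}}(\cO)
\]
is injective after applying $\sigma^*$, and so is injective in $\cC$.

Choose $m$ with $D'\subset D_m^a$, where $D_m=\Spec\C[w]/w^m$. Pullback from
$D_m^a$ to the stack of the chart $\widetilde Q_{a,D_m^a}$, followed by
$\pi_*$, takes the residue field to an object of $\cC$ by
Lemma~\ref{lem:perverse}. It is therefore an exact functor from finite graded
modules to $\cC$. By \eqref{eq:product}, $\sD_{\widetilde Q_{a,D'}}(\cO)$ is a
quotient of $N^{*a}$, where $N=\sD_{\widetilde Q_{1,D_m}}(\cO)$. Applying $r$,
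we find that $M$ is a subquotient of $r(V)*r(N)^{*a}$.
Lemmas~\ref{lem:wilson} and~\ref{lem:thick} finish the proof.
\end{proof}

\section{The action on Higgs bundles}
\label{sec:global}

\subsection{The moduli stacks}

Let $C=\mathbb P^1$ with coordinate $t$, let $\ell\geq3$, and write
$\cO(\ell)=\cO(\ell\cdot\infty)$. A \emph{Higgs bundle} is a pair
$F=(E,\phi)$ with $E$ of rank $n$ and $\phi$ a section of $\fsl(E)(\ell)$.
The torus $\TT$ acts on the derived stack of Higgs bundles by rotating $C$ and
scaling $\phi$. A characteristic polynomial
$b\in\bigoplus_{i=2}^nH^0(\cO(i\ell))$ determines a spectral curve $\Sigma_b$
and a discriminant $\Delta_b$. Define the open subset
\begin{equation}
\label{eq:base}
 B=\Bigl\{b:\ \Delta_b\neq0,\quad
 \sum_{z\in C,\ \ord_z\Delta_b\geq2}\ord_z\Delta_b\leq\ell\Bigr\},
\end{equation}
and let $\cM=\cM_\ell$ be the stack of Higgs bundles over $B$. Let $\delta(b)$
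be the colength of $\cO_{\Sigma_b}$ in its normalization. On $B$ we have
$\delta(b)\leq\ell/2$.

\begin{lemma}
\label{lem:moduli}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For $b\in B$ the curve $\Sigma_b$ is integral. If $F\in\cM$ and
$m<\ell/2$, every morphism $F\to F(m)$ is multiplication by a section of
$\cO_C(m)$.
\item The stack $\cM$ is smooth. For each $z\in C$, its map to the stack of
$PGL_n$-Higgs bundles on the divisor $2z$ is smooth.
\item The locus $\{\delta\geq k\}$ has codimension at least $k$ in $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the direct image on $C$ of the structure sheaf of the
normalization of $\Sigma_b$. It contains $\mathscr End(F)$. Its trace-free
part contains $\bigoplus_{i=1}^{n-1}\cO(-i\ell)$ with colength $\delta(b)$, so
it has no line subsheaf of degree greater than $\delta(b)-\ell\leq-\ell/2$.
This proves the second assertion of (i). It also gives $H^0(\mathcal A)=\C$,
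which proves the first.

The obstructions in (ii) lie in $\mathbb H^2$ of
$[\fsl(E)\to\fsl(E)(\ell)]$ and of its twist by $\cO(-2z)$. These groups are
dual to the spaces of trace-free maps $F\to F(-\ell-2)$ and $F\to F(-\ell)$,
which vanish by (i).

For (iii), let $y$ be the fiber coordinate on $\cO(\ell)$. The Tjurina algebra
of $\Sigma_b$ is spanned over $\cO_C$ by $1,y,\ldots,y^{n-2}$. It is killed by
$\Delta_b$ and supported over the multiple zeros of $\Delta_b$. By
\eqref{eq:base}, the tangent space of $B$ surjects onto it. The family is thus
versal for the singularities of $\Sigma_b$, and in a versal family of plane
curve singularities the locus $\{\delta\geq k\}$ has codimension at least $k$
\cite{DH88}.
\end{proof}

The \emph{spread} of $E=\bigoplus\cO(d_i)$ is $\max(d_i-d_j)$. Let $\cN$ be the
stack of all Higgs bundles with $E$ of spread at most $\ell/2$. It is a vector
bundle over the stack of such $E$.

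\begin{lemma}
\label{lem:codim}
The codimension of the complement of $\cM\cap\cN$, in $\cM$ and in $\cN$, tends
to infinity with $\ell$.
\end{lemma}

\begin{proof}
The stack $\cM$ has dimension $\chi(\fsl(E)(\ell))-\chi(\fsl(E))-1$. The locus
with a given bundle $E$ has dimension at most
$h^0(\fsl(E)(\ell))-h^0(\fsl(E))-1$. Its codimension is therefore at least
\[
 h^1(\fsl(E))-h^1(\fsl(E)(\ell))
 =\sum_{d_i>d_j}\min(d_i-d_j-1,\ell),
\]
which exceeds $\ell/2-1$ outside $\cN$.

In $\fsl_n(O)$ the condition $\ord\Delta\geq2$ has codimension at least two,
because the discriminant is a reduced polynomial on $\fsl_n$. The condition
$\ord\Delta\geq m$ has codimension at least $m/\deg\Delta$. To see this, choose
a linear coordinate in which $\Delta$ is monic; that coordinate must agree
with one of finitely many Puiseux roots to order $m/\deg\Delta$.

Given $k\geq1$, put $m=(k+1)\deg\Delta$ and let $\ell\geq2km$. If
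$(E,\phi)\in\cN\setminus\cM$, then $\Delta$ vanishes to order at least $m$
somewhere or has at least $k$ multiple zeros. Global sections of
$\fsl(E)(\ell)$ surject onto its sections over any divisor of degree at most
$\ell/2$. Allowing the points to move, each of the two conditions has
codimension at least $k$.
\end{proof}

\subsection{Local and global morphisms}

The determinant of $E$ is trivialized over $\mathbb A^1$ up to a constant.
Restriction to the formal disc at $0$ therefore defines
$\ev\colon\cM\to\overline\cY$. By Beauville--Laszlo gluing, the stack of pairs
of Higgs bundles identified away from $0$, by an isomorphism whose determinant
is a constant times a power of $t$, is
\[
 \mathfrak H=\cM\times_{\overline\cY}\overline\cX
 \cong\overline\cX\times_{\overline\cY}\cM.
\]
For $M\in\bH$, let $\widetilde M$ be its pullback to $\mathfrak H$, and let
$\Phi(M)$ be the pushforward of $\widetilde M$ along
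$h\colon\mathfrak H\to\cM\times\cM$. The pullback is coherent and satisfies
base change, since $M$ is defined at a finite jet level, where $\ev$ is a map
to a smooth stack; see \cite{CW25} for the general formalism. By base change,
$\Phi$ is a monoidal $D^b(\cV)$-linear functor to the category of kernels
$\QCoh(\cM\times\cM)$. We identify kernels with the functors they define.

The category $\QCoh(\cM)$ is the product of \emph{blocks} indexed by
$x=(d,w)\in\Z^2$, where $d=\deg E$ and $w$ is the weight of the scalar
automorphisms. Let $\Phi_x(M)$ be the restriction of $\Phi(M)$ to block $x$.
For homogeneous $M$ it takes values in block $x+|M|$. For $z\in\{0,\infty\}$,
let $\sW_z$ be the functor of tensoring with the fiber $E_z$. Let $\sH_z$ be
the functor defined by the correspondence of Higgs subsheaves $F'\subset F$ of
colength one at $z$. Thus $\Phi(\sW)=\sW_0$ and $\Phi(\sH)=\sH_0$.

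\begin{theorem}
\label{thm:ff}
Let $M,N\in\bC$ and $x\in\Z^2$. For $\ell\gg0$ and all $i\leq0$, both maps
\[
 \Hom(M,N[i])\longrightarrow\Hom(\Phi_xM,\Phi_xN[i])
 \longrightarrow\Hom(\sW_\infty\Phi_xM,\sW_\infty\Phi_xN[i])
\]
are bijective.
\end{theorem}

\begin{proof}
All three groups vanish for homogeneous objects of different degrees. By
rigidity we may therefore take $M=\mathbf1$ and $|N|=0$. Since
$\mathscr End(E_\infty)=\cO\oplus\fsl(E_\infty)$, the assertion about the second
map becomes
\begin{equation}
\label{eq:inserted}
 \Hom(\id_x,\fsl(E_\infty)\otimes\Phi_xN[i])=0\qquad(i\leq0).
\end{equation}
In this proof we include an isomorphism $\det E\cong\cO(d)$ in all moduli
problems. Then $\cM$ is a $\mu_n$-gerbe over a smooth variety, and block $x$
is the category of sheaves of weight $w$ modulo $n$.

\emph{Step 1: a filtration.}
Put $A=e^!N$, an ind-coherent complex on $\overline\cY$ with
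$R\Gamma(\overline\cY,A)=\RHom(\mathbf1,N)$. Let $\mathcal I\to\cM$ be the
restriction of $\mathfrak H$ to the diagonal. It is the group of
determinant-one automorphisms of the Higgs bundle over $C\setminus0$.
By base change, $\RHom(\id,\Phi N)$ is the complex of global sections of the
$!$-restriction of $\widetilde N$ to $\mathcal I$.

The support of $N$ bounds the pole order of these automorphisms independently
of $\ell$. For $\ell\gg0$, Lemma~\ref{lem:moduli}(i) shows that the restriction
is supported on $\mu_n\times\cM$. The group $\mu_n$ permutes these $n$
components freely. Passing to one weight therefore amounts to keeping only
the formal neighbourhood $\widehat{\mathcal I}$ of the unit section. This is a
formal group over $\cM$ with Lie algebra
\[
 \mathfrak l=\bigl[\Gamma(C\setminus0,\fsl(E))
 \xrightarrow{\ [\phi,-]\ }\Gamma(C\setminus0,\fsl(E)(\ell))\langle1\rangle\bigr],
\]
placed in degrees $0$ and $1$. The dualizing sheaf of a formal group has an
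exhaustive increasing filtration whose $k$th graded piece is
$\Sym^k\mathfrak l\otimes\omega_\cM$, placed on the unit section
\cite[Ch.~9, Sec.~5]{GR17}. By the projection formula,
$\RHom(\id_x,\Phi_xN)$ has an exhaustive increasing filtration with graded
pieces
\begin{equation}
\label{eq:pieces}
 R\Gamma(\cM,\Sym^k\mathfrak l\otimes\ev^*A)\qquad(k\geq0).
\end{equation}
The map induced by $\Phi_x$ is the pullback to the piece $k=0$.

\emph{Step 2: replacing $\cM$ by $\cN$.}
The object $N$ is bounded and defined at a finite jet level. Hence there is a
constant $c$, independent of $\ell$, such that the restriction of $N$ to any
fiber of $p_1$ lies in ordinary cohomological degrees $\geq-c$. The functor
$e^!$ is left exact and commutes with restriction to these fibers. So all
derived fibers of $\Sym^k\mathfrak l\otimes\ev^*A$, on $\cM$ and on $\cN$, lie
in degrees $\geq-c$. On a smooth stack, the local cohomology of such a complex
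along a closed subset of codimension $j$ lies in degrees $\geq j-c$.
By Lemma~\ref{lem:codim}, for $\ell\gg0$ we may replace $\cM$ by $\cN$ in
\eqref{eq:pieces} without changing cohomology in degrees $\leq0$.

Write $\cN\to\Bun'$ for the projection to the stack of bundles of spread at
most $\ell/2$. We also take $\ell$ so large that $\Bun'$ has complement of
codimension at least two in the stack $\Bun$ of all bundles with determinant
$\cO(d)$.

\emph{Step 3: invariant sections.}
Let $z_1,\ldots,z_m\in C$ be distinct, and let $V_j$ be a finite-dimensional
representation of $SL_n(\widehat\cO_{z_j})$. Denote the associated bundles on
$\Bun$ by the same letters, and forget the action of $\TT$ in this step. We
claim that
\begin{equation}
\label{eq:invariants}
 H^0\Bigl(\Bun',\bigotimes_jV_j\Bigr)
 =\bigotimes_jV_j^{SL_n(\widehat\cO_{z_j})}.
\end{equation}
A section extends to the smooth stack $\Bun$. Pull it back to the affine
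Grassmannian of $SL_n$ at a further point $z$, which surjects onto $\Bun$.
There the bundle is trivial, and the section is constant on points, because
the Grassmannian is an increasing union of connected projective varieties.
Its value is invariant under $SL_n(\cO(C\setminus z))$, which surjects onto
every finite product of jet groups. This proves \eqref{eq:invariants}.

\emph{Step 4: the graded pieces.}
Since $e_*$ is t-exact, $A$ is a filtered colimit of objects of
$\Coh(\overline\cY)^{\geq0}$. Cohomology on $\cN$ commutes with filtered
colimits, so in computing it we may assume that $A$ is such an object. Bounding
the pole order writes $\mathfrak l$ as a filtered union of two-term complexes
of vector bundles. Thus $J=\Sym^k\mathfrak l\otimes\ev^*A$ is a filtered
colimit of perfect complexes whose restrictions to the zero section $\sigma$
lie in total degrees $\geq0$.

Filter by powers of the ideal of the zero section. The part of
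$R\Gamma(\cN,J)$ of scaling degree zero acquires a finite filtration with
pieces
\[
 R\Gamma\bigl(\Bun',\Sym^j\cN^*\otimes(\sigma^*J)_{-j}\bigr)\qquad(j\geq0),
\]
and the $j$th piece lies in degrees $\geq j$. Hence the negative cohomology
vanishes, and $H^0$ is the kernel of
\begin{equation}
\label{eq:kernel}
 H^0\bigl(\Bun',\mathscr H^0(\sigma^*J)_0\bigr)\longrightarrow
 H^0\bigl(\Bun',\cN^*\otimes\mathscr H^1(\sigma^*J)_{-1}\bigr).
\end{equation}

Suppose $k\geq1$, and embed $\Sym^k\mathfrak l$ in $\mathfrak l^{\otimes k}$.
An element of the source of \eqref{eq:kernel} can then be evaluated at $k$
distinct points of $C\setminus\{0,\infty\}$, and it is determined by these
values. Each value is a section as in \eqref{eq:invariants} with the adjoint
representation at each of the $k$ points. Since $\fsl_n$ has no invariants,
the source vanishes. If $J$ is tensored with $\fsl(E_\infty)$, the same argument
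applies for every $k\geq0$, and \eqref{eq:inserted} follows.

Suppose $k=0$, and let $V_s$ be the terms of the Wilson line $\pH^0(A)$.
By \eqref{eq:invariants}, the kernel of \eqref{eq:kernel} consists of the
vectors $v\in V_0^{SL_n(O)}$ killed by the germs at $0$ of all global Higgs
fields. The annihilator of $v$ is an $SL_n(O)$-submodule of $\fsl_n(O)$
containing $t^m\fsl_n(O)$ for some $m$. If it contains an element with nonzero
constant term, it is all of $\fsl_n(O)$. Thus the kernel consists of the
invariant vectors killed by $\fsl_n(O)$, and its rotation-invariant part is
$H^0(\overline\cY,A)$.

The piece $k=0$ therefore computes $\Hom(\mathbf1,N[i])$ for $i\leq0$, and the
other pieces have no cohomology in these degrees.
\end{proof}

\subsection{The Fourier--Mukai transform}

The spectral correspondence identifies $\cM$ with the stack of rank-one
torsion-free sheaves on the fibers of the universal curve $\Sigma\to B$.
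Let $g$ be the arithmetic genus of these fibers. We regard sheaves of fixed
weight as twisted sheaves on the coarse space, whose components are the
relative compactified Jacobians. These are proper, flat, and Gorenstein of
relative dimension $g$ over $B$; let $\omega$ be their relative canonical
bundle.

\begin{theorem}[Arinkin, {\cite[Thms.~A and C]{Ari13}}]
\label{thm:Arinkin}
Consider the line bundle
\[
 \det R\Gamma(F\otimes F')\otimes\det R\Gamma(\cO)\otimes
 \det R\Gamma(F)^{-1}\otimes\det R\Gamma(F')^{-1}
\]
on the open part of $\cM\times_B\cM$ where $F$ or $F'$ is invertible. Its
underived direct image $\mathscr P$ on $\cM\times_B\cM$ is flat over each
factor, with maximal Cohen--Macaulay fibers. It defines an autoequivalence
$\sF$ of $\QCoh(\cM)$ whose inverse has kernel
$\mathscr P^\vee\otimes\omega[g]$.
\end{theorem}

Arinkin treats degree zero, for families of integral curves with planar
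singularities. The other degrees and weights reduce to that case
\'etale-locally on $B$, by choosing a smooth point of the curve. The sheaf
$\mathscr P$ is symmetric and, being canonical, is $\TT$-equivariant.
The functor $\sF$ permutes the blocks.

\begin{proposition}
\label{prop:WH}
For $z\in\{0,\infty\}$ there are isomorphisms of equivariant kernels
$\sF\sH_z\cong\sW_z\sF$ and $\sF\sW_z\cong\sH_z^t\sF$.
\end{proposition}

\begin{proof}
The second isomorphism is the transpose of the first. To prove the first, fix
a block and work on coarse spaces. Let $X$ be the Gorenstein scheme of triples
$(p,F,F')\in\Sigma\times_B\cM\times_B\cM$ with $F'$ in the given degree and
$\deg F=\deg F'+1$. It has dimension $\dim B+2g+1$. Let $\mathscr F$ be the
universal sheaf on $\Sigma\times_B\cM$. Conjugating the functor of tensoring
with $\mathscr F$ by $\sF$ gives the kernel
\[
 \mathscr K=\mathrm{pr}_*(\mathscr A\otimes\omega)[g],\qquad
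 \mathscr A=\mathscr P^\vee_{F,F''}\otimes\mathscr F_{p,F''}
 \otimes\mathscr P_{F',F''},
\]
where $\mathrm{pr}$ forgets $F''$. The three factors are flat over $F''$ with
maximal Cohen--Macaulay fibers, so $\mathscr A$ is maximal Cohen--Macaulay.
It follows that $\mathscr K$ lies in degrees $\leq0$ and that
$\mathscr K^\vee=\mathrm{pr}_*(\mathscr A^\vee)$ lies in degrees $\leq g$.

Let $X^\circ\subset X$ be the locus where $p$ is a smooth point of its curve.
There $\mathscr F_{p,F''}\otimes\mathscr P_{F',F''}\cong\mathscr P_{F'(p),F''}$
canonically. By Theorem~\ref{thm:Arinkin}, $\mathscr K|_{X^\circ}$ is the
structure sheaf of the graph $F=F'(p)$, which has codimension $g$.

Suppose that $(p,F,F')\notin X^\circ$ lies in the support of $\mathscr K$.
We argue as in \cite[Sec.~7]{Ari13}. Translation of $F''$ by
$L\in\operatorname{Pic}^0(\Sigma_b)$ multiplies $\mathscr A$ by the line
$\mathscr P_{F,L}^{-1}\otimes L_p\otimes\mathscr P_{F',L}$. These lines form a
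commutative extension of $\operatorname{Pic}^0(\Sigma_b)$ by $\mathbb G_m$.
It acts with weight one on a nonzero finite-dimensional cohomology group of
the fiber of $\mathscr K$, so it splits. Pull back along an Abel--Jacobi map
of the smooth locus of $\Sigma_b$. The factor $L_p$ becomes trivial because
$p$ is singular. Thus $F$ and $F'$ are isomorphic on the smooth locus.
By \cite[Sec.~7]{Ari13}, such pairs lie in a countable union of subvarieties
of dimension at most $g+\delta(b)$. By Lemma~\ref{lem:moduli}(iii), the
support of $\mathscr K$ outside $X^\circ$ has dimension at most $\dim B+g$, and
hence codimension greater than $g$.

Since $\mathscr K$ lies in degrees $\leq0$ and has support of codimension at
least $g$, its dual lies in degrees $\geq g$. Therefore $\mathscr K^\vee[g]$ is
a sheaf, and by the same reasoning so is $\mathscr K$. Thus $\mathscr K$ is a
Cohen--Macaulay sheaf of pure codimension $g$, and its support is the closure
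of the graph.

Let $Z$ be the space of Higgs subsheaves $F'\subset F$ of colength one at a
variable point $z\in C$. It has a proper map to $X$. This map is injective on
points, since by Lemma~\ref{lem:moduli}(i) two embeddings $F'\to F$ with
cokernel at $p$ are proportional. By Lemma~\ref{lem:moduli}(ii), $Z$ is smooth
over $C$ and is smooth-locally modelled on the variety of jets
$\phi_0+t\phi_1$ with a $\phi_0$-stable hyperplane. The point $p$ is singular
only if the eigenvalue $y$ on the quotient line is a multiple eigenvalue.
This defines an irreducible divisor, at whose generic point $\phi_0$ is
regular. There the remaining equation
$\partial_t\det(y-\phi_0-t\phi_1)|_{t=0}=0$ is a nonzero linear condition on
$\phi_1$. So the part of $Z$ outside $X^\circ$ has codimension at least two.

Both $\mathscr K$ and the direct image of $\cO_Z$ are now Cohen--Macaulay
sheaves with the same support. They are equivariantly isomorphic outside a
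subset of codimension at least two in that support, and hence everywhere.
Push forward along $\Sigma\to C\times B$ and restrict to $z$.
\end{proof}

From now on we precompose $\sF$ with the twist $\langle(n-1)w\rangle$ on each
block $(d,w)$. With $\sH_z^\vee=\sH_z^t\langle n-1\rangle$, the proposition
becomes
\begin{equation}
\label{eq:WH}
 \sF\sH_z\cong\sW_z\sF,\qquad\sF\sW_z\cong\sH_z^\vee\sF
 \qquad(z=0,\infty).
\end{equation}

\section{Transport of the heart}
\label{sec:transport}

\subsection{Passing to the limit}

Fix a nonprincipal ultrafilter on the integers $\ell\geq3$, and let $\Bbbk$ be
the corresponding ultrapower of $\C$. It is an algebraically closed field of
the same cardinality as $\C$. The ultraproduct of a sequence of categories has
sequences of objects as its objects, and ultraproducts of morphism spaces as
its morphism spaces.

For $X\in\bC$, let $\langle X\rangle$ be the category of subquotients of finite
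sums of copies of $X$. It is the category of finite-dimensional modules over a
finite-dimensional algebra $A_X$ \cite[Sec.~2]{Del90}. Let $\bC_\Bbbk$ be the
full subcategory of the ultrapower of $\bC$ formed by the subquotients of
constant sequences. It is the union of the categories of finite-dimensional
$A_X\otimes\Bbbk$-modules, that is, the extension of scalars of $\bC$ to
$\Bbbk$. Its simple objects are the constant sequences of simple objects.

Put $\Psi(M)=\sF^{-1}\Phi(M)\sF$, and let $\Psi_x(M)$ be its restriction to
block $x$. Applying $\Phi_x$ and $\Psi_x$ termwise defines functors from
$\bC_\Bbbk$ to the ultraproduct of the triangulated categories of kernels.
They take short exact sequences to exact triangles.

\begin{lemma}
\label{lem:limit}
The functors $\Phi_x$, $\sW_\infty\Phi_x$, and $\Psi_x$ are fully faithful on
$\bC_\Bbbk$. There are no morphisms of negative degree between two objects in
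the image of any one of them.
\end{lemma}

\begin{proof}
The assertion for $\Psi_x$ follows from that for $\Phi$ on another block.
Fix $X$. For $\ell\gg0$, Theorem~\ref{thm:ff} applies to all pairs of simple
objects of $\langle X\rangle$, and to the pair formed by a projective
generator $P$ and an injective cogenerator $I$ of $\langle X\rangle$. The
vanishing in negative degrees extends to all of $\langle X\rangle$ by
induction on length. The three spaces of degree-zero morphisms in the theorem
are then left exact in each variable. Presentations by $P$ and
copresentations by $I$ show that they agree on all of $\langle X\rangle$.
\end{proof}

\subsection{An equivalence for each block}

\begin{proposition}
\label{prop:transport}
For each $x\in\Z^2$ there are an autoequivalence $\sS_x$ of $\bC_\Bbbk$ and an
isomorphism $\Phi_x\cong\Psi_x\sS_x$. Moreover $\sS_x(\sH)\cong\sW$ and
$\sS_x(\sW)\cong\sH^\vee$.
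\end{proposition}

\begin{proof}
Call $M$ \emph{transportable} if $\Phi_xM\cong\Psi_xM'$ for some
$M'\in\bC_\Bbbk$. By \eqref{eq:WH} and its adjoints, words are transportable.
For a word $M$, Lemma~\ref{lem:limit} then gives
\begin{equation}
\label{eq:mixed}
 \Hom(\Phi_xM,\Psi_xN[i])=0=\Hom(\Psi_xN,\Phi_xM[i])
 \qquad(i<0,\ N\in\bC_\Bbbk).
\end{equation}
The first vanishing is preserved by extensions, summands, and $[1]$ in the
variable $M$. The second is preserved by extensions, summands, and $[-1]$.
By Proposition~\ref{prop:aisle} and its dual, \eqref{eq:mixed} holds for every
simple $M$, and hence for every $M\in\bC_\Bbbk$.

Let $f$ be a morphism between transportable objects. By full faithfulness,
$\Phi_xf$ is isomorphic to $\Psi_xf'$ for a morphism $f'$ in $\bC_\Bbbk$.
Their common cone $J$ lies in two exact triangles
\[
 \Phi_x(\ker f)[1]\to J\to\Phi_x(\operatorname{coker}f),\qquad
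 \Psi_x(\ker f')[1]\to J\to\Psi_x(\operatorname{coker}f').
\]
By Lemma~\ref{lem:limit} and \eqref{eq:mixed}, there are no morphisms of degree
$0$ or $-1$ from either first term to either third term. The identity of $J$
therefore extends uniquely to mutually inverse morphisms of the triangles
\cite[Prop.~1.1.9]{BBD82}. Thus the kernel, cokernel, and image of $f$ are
transportable.

Each simple object is the image of a morphism between words, by
Proposition~\ref{prop:aisle}, so it is transportable. Dividing by one simple
subobject at a time shows that quotients of transportable objects are
transportable. Taking kernels gives the same for subobjects.
By Theorem~\ref{thm:subquotient}, every object is transportable.

The argument is symmetric in $\Phi$ and $\Psi$. Hence the fully faithful
functors $\Phi_x$ and $\Psi_x$ have the same essential image, and we set
$\sS_x=\Psi_x^{-1}\Phi_x$.
\end{proof}

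\subsection{The monoidal structure}

Since $\Phi$ and $\Psi$ are monoidal and $\cV$-linear, the functors $\sS_x$ are
$\cV$-linear and carry associative, unital isomorphisms
\begin{equation}
\label{eq:dynamical}
 m_x\colon\sS_{x+|N|}(M)*\sS_x(N)\xrightarrow{\ \sim\ }\sS_x(M*N).
\end{equation}
We must remove the dependence on $x$. Given $y\in\Z^2$, call a family of
$\cV$-linear isomorphisms $\theta_x\colon\sS_x\to\sS_{x+y}$
\emph{multiplicative} if \eqref{eq:dynamical} identifies $\theta_x(M*N)$ with
$\theta_{x+|N|}(M)*\theta_x(N)$.

\begin{proposition}
\label{prop:monoidal}
The category $\bC$ has a $\cV$-linear monoidal autoequivalence
$\overline\sS$ with $\overline\sS(\sH)\cong\sW$ and
$\overline\sS(\sW)\cong\sH^\vee$.
\end{proposition}

\begin{proof}
Let $\mathsf X$ be $\sH_\infty$ or $\sW_\infty$, and let $y$ be its degree,
$\varepsilon_1=(1,0)$ or $\varepsilon_2=(0,1)$ respectively. Operators at $0$
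and at $\infty$ commute, by isomorphisms that are natural and compatible with
convolution. By \eqref{eq:WH}, $\mathsf X$ commutes in this sense with both
$\Phi$ and $\Psi$. We obtain isomorphisms
\[
 \mathsf X\Psi_x(\sS_xM)\cong\mathsf X\Phi_x(M)\cong\Phi_{x+y}(M)\mathsf X
 \cong\Psi_{x+y}(\sS_{x+y}M)\mathsf X\cong\mathsf X\Psi_x(\sS_{x+y}M).
\]
The functor $\mathsf X\Psi_x$ is fully faithful by Lemma~\ref{lem:limit}.
Indeed, $\sH_\infty\Psi\cong\sF^{-1}\sW_\infty\Phi\sF$ and
$\sW_\infty\Psi_x\sS_x\cong\sW_\infty\Phi_x$. The displayed composite therefore
comes from a unique isomorphism $\sS_xM\to\sS_{x+y}M$. Each step is compatible
with convolution, so we get multiplicative families
\[
 \alpha_x\colon\sS_x\to\sS_{x+\varepsilon_1},\qquad
 \beta_x\colon\sS_x\to\sS_{x+\varepsilon_2}.
\]

Their commutator
$u_x=(\alpha_{x+\varepsilon_2}\beta_x)^{-1}\beta_{x+\varepsilon_1}\alpha_x$
is a multiplicative family of automorphisms. It acts by a scalar on each
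simple object, and this scalar is unchanged by grading shifts. Both $\sH*\sW$
and $\sW*\sH$ have a shift of $\cP_{\omega_1,\omega_1}$ as a composition
factor, so
\[
 u_{x+\varepsilon_2}(\sH)\,u_x(\sW)=u_{x+\varepsilon_1}(\sW)\,u_x(\sH).
\]
Hence there are $c_x\in\Bbbk^\times$ with $u_x(M)=c_{x+|M|}/c_x$ for $M=\sH$
and $M=\sW$. This formula holds for their duals because
$\mathbf1\subset M*M^\vee$. It holds for homogeneous words by multiplicativity,
and for all homogeneous objects by Theorem~\ref{thm:subquotient}.

Choose $b_x\in\Bbbk^\times$ with $b_{x+\varepsilon_1}/b_x=c_x^{-1}$, and
multiply $\beta_x(M)$ by $b_{x+|M|}/b_x$. The family $\beta$ remains
multiplicative, and now $u_x=1$. Composing the $\alpha$'s and $\beta$'s along
lattice paths gives isomorphisms $\theta_{x,x'}\colon\sS_x\to\sS_{x'}$ that are
independent of the path. For each $y$, the family $\theta_{x,x+y}$ is
multiplicative. Consequently $m_0\circ(\theta_{0,|N|}(M)*\id)$ is a
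$\cV$-linear monoidal structure on $\sS_0$.

It remains to return from $\Bbbk$ to $\C$. By Theorem~\ref{thm:subquotient},
$\bC$ is a countable increasing union of categories $\langle X\rangle$. The
algebras $A_X$, the bimodules that describe the inclusions, convolution, and
the action of $\cV$, and all coherence isomorphisms are given by countably
many structure constants. So $\bC$, with these structures and the objects
$\sH$ and $\sW$, is defined over a countable subfield $\Bbbk_0\subset\C$.
The fields $\Bbbk$ and $\C$ are algebraically closed and have the same
transcendence degree over $\Bbbk_0$, so they are isomorphic over $\Bbbk_0$.
Such an isomorphism identifies $\bC_\Bbbk$ with $\bC$ and turns $\sS_0$ into
the required $\C$-linear functor.
\end{proof}

\section{S-duality}
\label{sec:S}

\begin{theorem}
\label{thm:S}
There is a t-exact, $D^b(\Rep\TT)$-linear monoidal autoequivalence $\sS$ of
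$\cH$ with $\sS(\sH)\cong\sW$ and $\sS(\sW)\cong\sH^\vee$. It induces a
monoidal autoequivalence of the ungraded category $\Coh^{G_O}(\cR)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:Db}, the functor $\overline\sS$ of
Proposition~\ref{prop:monoidal} extends to a $D^b(\cV)$-linear monoidal
autoequivalence of $\bH$. Tensor it with the identity of $\cH^Z$ and use
\eqref{eq:kunneth}. The resulting functor $\sS$ permutes the simple objects of
$\cC$, so it is t-exact. The map $\cX\to\cX/\TT$ is smooth and affine, so
equivariant objects generate the ungraded category under cones and direct
summands. That category is therefore the base change of $\cH$ along the
forgetful functor $D^b(\Rep\TT)\to D^b(\mathrm{Vect})$, and the last assertion
follows.
\end{proof}

Let $\sT$ be the functor of tensoring with the relative determinant line of
$L$ and $L'$. As in \cite[Sec.~7.1]{Liu26}, it is a monoidal autoequivalence.
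It is t-exact because this line has scaling degree zero. Assign to $\sS$ and
$\sT$ the transformations
\[
 (\lambda,\mu)\mapsto(-\mu,\lambda),\qquad
 (\lambda,\mu)\mapsto(\lambda,\lambda+\mu)
\]
of $\Z^n\times\Z^n=\Z^n\otimes\Z^2$. They generate $SL_2(\Z)$.

\begin{theorem}
\label{thm:labels}
Let $\mathsf G$ be a composite of the functors $\sS^{\pm1}$ and $\sT^{\pm1}$,
and let $\gamma\in SL_2(\Z)$ be the corresponding composite of
transformations. Then $\mathsf G(\cP_{\lambda,\mu})$ is a grading shift of
$\cP_{\gamma(\lambda,\mu)}$.
\end{theorem}

\begin{proof}
Where $\phi(0)$ has distinct eigenvalues, every $\phi$-stable lattice splits
into eigenlattices. After ordering the eigenvalues, $\cX$ becomes an open part
of the corresponding groupoid for the diagonal torus. Restricting to a
constant regular diagonal $\phi$, forgetting the scaling action, and taking
characters defines a ring homomorphism
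\[
 \rho\colon K_0(\cC)\longrightarrow\mathcal Q^{S_n},\qquad
 \mathcal Q=\mathbb Q(v)\langle X_i^{\pm1},Y_i^{\pm1}\rangle.
\]
Here $v$ is the rotation character, $Y_iX_i=vX_iY_i$, and variables with
different indices commute. The Koszul shift acts by $-1$. The objects
$\sW,\sW^\vee,\sH,\sH^\vee$ map to $\sum X_i$, $\sum X_i^{-1}$, $\sum Y_i$,
and $\sum Y_i^{-1}$.

For a simple object $S$, let $\Xi(S)$ be the set of exponents
$(\lambda',\mu')$ of the monomials $Y^{\lambda'}X^{\mu'}$ in $\rho(S)$. If $S$
has label $(\lambda,\mu)$ with $\lambda$ dominant, Theorem~\ref{thm:CW} shows:
\begin{itemize}
\item[$(*)$] each $\lambda'$ lies in the convex hull of $S_n\lambda$, and
$(\lambda,\mu')\in\Xi(S)$ exactly when $\mu'$ is a weight of the irreducible
representation with extreme weight $\mu$ of the centralizer of $\lambda$.
\end{itemize}
Hence the elements $\rho(\cP_{\lambda,\mu})$ are linearly independent.

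The four sums above generate $\mathcal Q^{S_n}$. Indeed, put
$p_{(a,b)}=\sum_iY_i^aX_i^b$. For linearly independent $u,u'\in\Z^2$, the
commutator $[p_u,p_{u'}]$ is a nonzero multiple of $p_{u+u'}$. This produces
every $p_u$, and these power sums generate the invariants in characteristic
zero. So the elements $\rho(\cP_{\lambda,\mu})$ form a basis of
$\mathcal Q^{S_n}$, and $\sS$ induces an automorphism of this algebra. On the
generators, and hence everywhere, it is given by $Y_i\mapsto X_i$ and
$X_i\mapsto Y_i^{-1}$. The functor $\sT$ multiplies $Y^{\lambda'}X^{\mu'}$ by
$X^{\lambda'}$ and a power of $v$. We conclude that
\begin{equation}
\label{eq:support}
 \Xi(\mathsf GS)=\gamma\,\Xi(S).
\end{equation}

Put $\xi=(n,n-1,\ldots,1)$, and let $\Pi(S)\subset\mathbb R^2$ be the convex
hull of the image of $\Xi(S)$ under the $SL_2(\Z)$-equivariant map
$(\lambda',\mu')\mapsto(\xi\cdot\lambda',\xi\cdot\mu')$. By $(*)$, the face on
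which the first coordinate is maximal comes from the pairs $(\lambda,\mu')$.
Its two endpoints, which may coincide, have unique preimages in $\Xi(S)$,
given by the highest and the lowest weight. Both preimages lie in the
$S_n$-orbit of $(\lambda,\mu)$.

Apply this to all the simple objects $\mathsf GS$. By \eqref{eq:support}, the
endpoints of every face of $\Pi(S)$ in a rational direction have unique
preimages, and these lie in a common $S_n$-orbit. Going around the lattice
polygon $\Pi(S)$, we find that the preimages of all its vertices lie in one
orbit, which is the label of $S$. By \eqref{eq:support}, this description of
the label is $SL_2(\Z)$-equivariant.
\end{proof}

This completes the proof of Theorem~A. The construction of $\sS$ involves
choices, among them the ultrafilter. We do not prove that $\sS$ is unique, or
that $\sS$ and $\sT$ satisfy the modular relations as functors. The argument
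is specific to $GL_n$ in two places: Section~\ref{sec:generation} uses
minuscule coweights and Quot schemes, and Section~\ref{sec:global} uses
spectral curves. The conjectures for other reductive groups are not proved
here.

\begingroup
\raggedright
\endgroup

\end{document}
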